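# Kardar-Parisi-Zhang line shape for a weakly damped discrete Gross-Pitaevskii equation: a proof

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the sound peaks of the discrete Gross-Pitaevskii equation (GPE), coupled to a number-conserving heat bath, have the Kardar-Parisi-Zhang (KPZ) shape at low temperature $T$. The bath acts only on the phases, and its strength may vanish as a small power of $T$. We show that the two sound modes follow independent stochastic Burgers equations, with an error that is a power of $T$. This holds on lengths and times that exceed the KPZ crossover scales by powers of $1/T$. In that window the density correlation converges to the Prähofer-Spohn function, with line width $\frac32\sqrt T\,|k|^{3/2}$ and no adjustable parameter.

*Introduction:* Sound in a one-dimensional fluid is expected to decay at a rate $|k|^{3/2}$ [1,2], with a line shape fixed by the stationary KPZ scaling function $f_{\rm KPZ}$ [3]. The low-temperature Bose gas is a natural place to look for this behavior. Kulkarni and Lamacraft observed the exponent in simulations of a discrete GPE [4]. Kulkarni, Huse and Spohn explained it by adding noise and diffusion to the Euler equations and assuming that the two sound modes decouple [5]. Their numerical peaks had the predicted shape, but the width had to be fitted. Mendl and Spohn included the energy mode [6]. Alilou et al. recently obtained an approximate KPZ line shape from a self-consistent Born approximation [7].

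These treatments rest on closure assumptions. The closest rigorous result is that of Hayashi and Olla [8], who derive two uncoupled stochastic Burgers equations for a weakly anharmonic chain with momentum exchange. Da Cunha and Sasada do so for an exclusion process [9]. Both works belong to the theory of weakly asymmetric limits [10]. They stop at the crossover scale, where nonlinearity and diffusion are comparable and the peak does not yet have the shape $f_{\rm KPZ}$.

In this Letter we derive the mapping of Ref. [5] from a microscopic equation, and carry it a power of $1/T$ beyond the crossover scale. This yields the exponent $3/2$, the scaling function and the width in a single limit. To our knowledge it is the first proof of KPZ scaling for a nonlinear Schrödinger lattice. The nonlinearity is held fixed. The proof must handle a Gibbs state that is not a product measure, a velocity that is conserved only up to phase slips, and degenerate noise. We remove the nonresonant interactions by a normal form, and control the resonant short waves by an energy estimate for the difference of two semigroups. The idea of that estimate comes from the comparison of exclusion processes by Quastel and Sarkar [11]. The result needs the bath, and we make no claim about the purely Hamiltonian equation.

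*Discrete GPE and its sound modes:* Set the mass, lattice spacing and mean density to one, and fix $g>0$. On a ring of $N$ sites let

$$H=\sum_j\Big[\tfrac12|\psi_{j+1}-\psi_j|^2+\tfrac g2(|\psi_j|^2-1)^2\Big],\qquad \sum_j|\psi_j|^2=N .\tag{1}$$

With $\psi_j=\sqrt{\rho_j}\,e^{i\theta_j}$, the dynamics is the Stratonovich equation

$$i\partial_t\psi_j=\frac{\partial H}{\partial\bar\psi_j}+\Big(\gamma\frac{\partial H}{\partial\theta_j}-\sqrt{2\gamma T}\,\xi_j\Big)\psi_j ,\tag{2}$$

where the $\xi_j(t)$ are independent white noises. For $\gamma=0$ this is the discrete GPE. The bath is that of Hannani and Olla [12], and it preserves the particle number and the Gibbs measure. We start from the Gibbs measure $\propto e^{-H/T}$, conditioned on zero winding, $\sum_j\arg(\psi_{j+1}/\psi_j)=0$.

Put $\epsilon=\sqrt T$, $\rho_j=1+\epsilon r_j$ and $\arg(\psi_{j+1}/\psi_j)=\epsilon v_j$. Fourier transforms are $r_k=N^{-1/2}\sum_je^{-ikj}r_j$, with $k\in(2\pi/N)\mathbb Z$ taken modulo $2\pi$. The normal modes are

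$$\phi^\pm_k=(\sqrt g\,r_k\pm v_k)/\sqrt2 .\tag{3}$$

Define

$$G=\frac{3\epsilon}{4\sqrt2},\qquad \lambda=2\sqrt2\,G=\tfrac32\sqrt T,\qquad \ell=\frac{\gamma^2}{4G^2},$$

$$c=\sqrt g\,(1-\sigma T),\qquad \sigma=\frac{2g^2+8g+5}{8\sqrt g\,(g+1)^{3/2}} .\tag{4}$$

Let $u^\pm$ be independent stationary Cole-Hopf solutions, with zero spatial mean on a circle of length $N$, of

$$\partial_tu^\pm\pm\partial_x\big[cu^\pm+G(u^\pm)^2\big]=\tfrac\gamma2\partial_x^2u^\pm+\sqrt\gamma\,\partial_x\xi^\pm .\tag{5}$$

Here $\xi^\pm$ are space-time white noises, and the modes $u_k^\pm$ are normalized to unit variance. The crossover length of (5) is $\ell\sim\gamma^2/T$, and the crossover time is $\ell^2/\gamma$.

**Theorem 1.** *There is an absolute constant $\kappa_0>0$ such that the following holds for $0<\kappa\le\kappa_0$ and small $T$. Suppose that*

$$T^\kappa\le\gamma\le1,\qquad \ell\le N\le T^{-1-\kappa},\qquad 0\le t_1\le\dots\le t_n\le T^{-2-\kappa}.$$

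*Let $f_i^\pm$ be smooth functions of the modes in $I=\{k:0<|k|\le T^{1-4\kappa}\}$, bounded by one together with their first three derivatives. Then, with $C=C(g,\kappa,n)$,*

$$\Big|\mathbb E\prod_{i,\pm}f_i^\pm(\phi^\pm(t_i))-\mathbb E\prod_{i,\pm}f_i^\pm(u^\pm(t_i))\Big|\le CT^{4\kappa/5}.\tag{6}$$

**Theorem 2.** *Let $T\to0$ with $\gamma$ and $N$ as above. Let $k>0$ satisfy $k\ell\to0$ and $(N/\ell)(k\ell)^{3/2}\to\infty$. Fix $\tau>0$ and set $t=\tau/(\lambda k^{3/2})$. Then*

$$\mathbb E\big[\bar\phi^\pm_k(0)\phi^\pm_k(t)\big]=e^{\mp ickt}\hat f_{\rm KPZ}(\tau^{2/3})+o(1),\qquad \mathbb E\big[\bar\phi^\mp_k(0)\phi^\pm_k(t)\big]=o(1).\tag{7}$$

*Consequently the structure factor $\hat S(k,t)=\mathbb E[\bar\rho_k(0)\rho_k(t)]$ satisfies*

$$\hat S(k,t)=\frac Tg\Big[\cos(ckt)\,\hat f_{\rm KPZ}\big(k(\lambda t)^{2/3}\big)+o(1)\Big].\tag{8}$$

For example, $\gamma=T^\kappa$ and $N=\lfloor T^{-1-\kappa}\rfloor$ allow all $T\ll k\ll T^{1-2\kappa}$. Equation (8) has the form proposed in Ref. [5]. The coupling matrix printed there, evaluated at susceptibility $T/g$, gives twice our $\lambda$. Our $G$ agrees with the three-phonon vertex of Ref. [7].

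*Hydrodynamic equations and phase slips:* Set $K=T^{-4\kappa}$ and $\Lambda=KT$, so that $I=\{0<|k|\le\Lambda\}$. We call the modes in $I$ low. The hypotheses give

$$\gamma^{-1}\le K^{1/4},\qquad \tfrac89K^{-1/2}\le NT\le K^{1/4},\qquad |I|\le K^{5/4},\qquad t\le K^{1/4}\epsilon^{-4}.$$

Constants $C,C_p$ may depend on $g$ and $\kappa$. The letter $M$ denotes absolute constants.

With $a_j=(r_j+r_{j+1})/2$ and $b_j=(r_{j+1}-r_j)/2$, we have $H=\sum_jV(\epsilon a_j,\epsilon b_j,\epsilon v_j)$, where

$$\begin{aligned}V(a,b,z)&=1+a-\sqrt{(1+a)^2-b^2}\,\cos z+\tfrac g2(a^2+b^2)\\&=\tfrac12\big[ga^2+(g+1)b^2+z^2\big]+\tfrac12a(z^2-b^2)+\tfrac12a^2b^2+\tfrac18b^4-\tfrac14b^2z^2-\tfrac1{24}z^4+\cdots\end{aligned}\tag{9}$$

Cut off $V$ minus its quadratic part with a smooth radial function of small support. This gives a uniformly convex function $\tilde V$, even in $z$, whose derivatives of each order $\ge2$ are bounded. It equals $V$ on a ball about the origin. Call a configuration good if all its bonds lie in that ball.

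Let $\mathcal H=T^{-1}\sum_j\tilde V$, and let $\mu\propto e^{-\mathcal H}$ on $\mathcal X=\{x=(r,v):\sum r_j=\sum v_j=0\}$. Put $J_j=\partial\mathcal H/\partial v_j$, $P_j=\partial\mathcal H/\partial r_j$ and $d_q=e^{iq}-1$. On good configurations, (2) coincides with the continuity and Euler equations

$$\dot r_q=\bar d_qJ_q,\qquad \dot v_q=-d_qP_q-\gamma|d_q|^2J_q+\sqrt{2\gamma}\,d_q\xi_q .\tag{10}$$

These preserve $\mu$. Let $\mathcal L$ be their generator. Then $\mathcal L(FF')=F\mathcal LF'+F'\mathcal LF+2\Gamma(F,F')$, where

$$\Gamma(F,F')=\gamma\sum_q|d_q|^2\frac{\partial F}{\partial v_q}\frac{\partial F'}{\partial v_{-q}} .\tag{11}$$

Write $\Gamma(F)=\Gamma(F,\bar F)$ and $\mathcal E(F)=\mathbb E_\mu\Gamma(F)$. For real $F$ we have $\mathcal E(F)=-\mathbb E_\mu[F\mathcal LF]$.

Uniform convexity gives the logarithmic Sobolev inequality, and hence [13]

$$\|F-\mathbb E_\mu F\|_p\le C_p\big\||\nabla F|\big\|_p,\qquad 2\le p<\infty .\tag{12}$$

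Translation invariance and the constraints give $\mathbb E_\mu x_j=0$. Thus $\|x_j\|_p\le C_p$.

**Lemma 1.** *The process (2) and the stationary process (10) can be coupled to agree up to time $T^{-2-\kappa}$, outside an event of probability smaller than every power of $T$.*

*Proof.* Itô's formula for $\sum_j|x_j|^{2p}$ and stationarity give

$$\mathbb E\sup_{s\le t}\max_j|x_j(s)|^{2p}\le C_pN(1+t).$$

So (10) stays good with the required probability. The two initial measures agree when conditioned on being good. It remains to show that the initial measure of (2) is good with the required probability.

The transfer kernel $\mathcal K=e^{-V/T}$ on $L^2(d\rho\,d\theta)$ is positive definite and has Hilbert-Schmidt norm at most $C$. Testing on the indicator of $|\rho-1|\le\epsilon$ shows that its operator norm $\Omega$ is at least $T/C$. Its restriction to bad bonds has Hilbert-Schmidt norm at most $e^{-1/(CT)}$.

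Without constraints, the total weight is $\operatorname{Tr}\mathcal K^N\ge\Omega^N$. By a union bound over bonds, bad configurations have weight at most $e^{-1/(CT)}\Omega^N$, after increasing $C$. The last bound persists after inserting $\delta(\sum\rho_j-N)$. To see this, use the delta function to integrate out one site away from the bad bond. Then bound the two adjacent kernels by the $L^2$ functions $e^{-g(\rho-1)^2/4T}$ of the neighboring sites.

For a lower bound, let $Z(m)=\int_{\mathcal X}e^{-\mathcal H(x+m)}dx$, where $m\in\mathbb R^2$ is a constant shift of $(r,v)$. By Prékopa's theorem [14], $-\log Z(m)-N|m|^2/C$ is convex. Its gradient at zero is $N\mathbb E_\mu(P_j,J_j)=O(N\epsilon)$. Hence $Z(m)\le e^{CNT}Z(0)$.

The unconstrained good configurations have weight at least $\Omega^N/2$. They involve at most $N+1$ winding numbers and a bounded range of mean densities. Therefore the good configurations with $\sum\rho_j=N$ and zero winding have weight at least $N^{-C}e^{-CNT}\Omega^N$. Since $NT=o(1/T)$, the lemma follows. ∎

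The modes (3) of the process (2) are bounded by a power of $1/T$. It therefore suffices to prove both theorems for the stationary process (10).

*Equilibrium estimates:* Write $X\prec y$, or $X=O_\prec(y)$, if $\|X\|_{L^p(\mu)}\le C_pK^My$ for every $p$, with $M$ independent of $p$ and $\kappa$. Thus $\max_j|x_j|\prec1$ and $N^{-1/2}\prec\epsilon$. For $k\in I$ we have $|k|\prec\epsilon^2$ and $|k|^{-1}\prec\epsilon^{-2}$.

For $q\ne0$, integration by parts gives

$$\mathbb E[FJ_q]=\mathbb E\frac{\partial F}{\partial v_{-q}},\qquad \mathbb E[FP_q]=\mathbb E\frac{\partial F}{\partial r_{-q}} .\tag{13}$$

A *local function* is a smooth function of a fixed number of neighboring sites, bounded together with its gradient by a fixed polynomial. For a local function $A$, let $A_q$ be the Fourier transform of its translates. With $g_q=g+\sin^2(q/2)$, Taylor's formula gives

$$\begin{aligned}J_q&=v_q+\epsilon J^{(2)}_q+\epsilon^2J^{(3)}_q+\epsilon^3A_q,\\ P_q&=g_qr_q+\epsilon P^{(2)}_q+\epsilon^2P^{(3)}_q+\epsilon^3A'_q .\end{aligned}\tag{14}$$

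Here $A,A'$ are local, and superscripts give the degrees of homogeneous local polynomials. From (9),

$$J_j^{(2)}=a_jv_j,\qquad P_j^{(2)}=\tfrac14(v_j^2+v_{j-1}^2-b_j^2-b_{j-1}^2)+\tfrac12(a_jb_j-a_{j-1}b_{j-1}).$$

A *form* of degree $n$ is an expression

$$\Phi_k=N^{(1-n)/2}\sum_{q_1+\dots+q_n=k}w(q_1,\dots,q_n)\,A^1_{q_1}\cdots A^n_{q_n},\qquad |w|\le C,\tag{15}$$

with local $A^i$. It is *polynomial* if every $A^i$ is $r$ or $v$.

**Lemma 2.** *Every form satisfies $|\nabla\Phi_k|\prec1$ and $\Phi_k\prec1+\sqrt N\,1_{k=0}$. For $k\neq0$, a quadratic polynomial form is $O_\prec\big((N^{-1}\sum|w|^2)^{1/2}\big)$. A cubic polynomial form with $k\ne0$, supported on $\max|q_i|\le\epsilon^{2/5}$, is $O_\prec(\epsilon^{1/5})$.*

*Proof.* The Jacobian of $x\mapsto(A_j)_j$ is banded, so its operator norm is $O_\prec(1)$. Together with (12), this settles $n=1$.

For $n>1$, let $\Phi^{i,q}$ be the form of degree $n-1$ obtained by fixing $q_i=q$ and deleting that factor. The chain rule and Parseval's identity give

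$$|\nabla\Phi_k|^2\le O_\prec(1)\sum_i\frac1N\sum_q|\Phi^{i,q}_{k-q}|^2 .\tag{16}$$

By induction this is $O_\prec(1)$. For $k\ne0$, translation invariance gives $\mathbb E\Phi_k=0$, so (12) applies. For $k=0$, use $\Phi_0=N^{-1/2}\sum_qA^1_q\Phi^{1,q}_{-q}\prec\sqrt N$.

The quadratic refinement is immediate from (16). For the cubic one, only $O(N\epsilon^{2/5})$ values of $q$ enter (16), and the term $q=k$ contributes $O_\prec(\epsilon^{4/5})$. ∎

**Lemma 3.** *For $k\in I$,*

$$\mathbb E|\phi_k^\pm|^2=1+\sigma T+O_\prec(\epsilon^3).\tag{17}$$

*Third moments of the low modes are $O_\prec(\epsilon)$. If $F$ is a smooth function of the low modes $(\phi^+,\phi^-)$ with Lipschitz constant $O_\prec(1)$, then $\mathbb E_\mu F$ differs from its standard Gaussian value by $O_\prec(\epsilon)$.*

*Proof.* By (14), $\phi_k^\pm=(P_k/\sqrt g\pm J_k)/\sqrt2+O_\prec(\epsilon)$. By (13), the leading term obeys the standard Gaussian integration by parts rule on functions of the low modes. This proves the claim about third moments.

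For $F$ we use Stein's method. The Ornstein-Uhlenbeck semigroup gives a solution of $(\Delta-\phi\cdot\nabla)\Psi=F-\mathbb E_{\rm Gauss}F$ with $|\nabla\Psi|\le\sup|\nabla F|$. The $\mu$-expectation of the left side is $O_\prec(\epsilon)$ by the same rule.

Next, replace one factor $v_q$ by $J_q$, or $r_q$ by $P_q/g_q$, and use (13) and Lemma 2. This shows that second moments of modes, and then covariances of quadratic polynomial forms at $k\ne0$, have their Gaussian values up to $O_\prec(\epsilon)$. Write $s=\sin^2(q/2)$ and $\langle\cdot\rangle=\int_{-\pi}^\pi\cdot\,dq/2\pi$. For $k\in I$, Wick's rule gives, up to $O_\prec(\epsilon)$,

$$\mathbb E|J_k^{(2)}|^2=\langle(1-s)/g_q\rangle,\qquad \mathbb E|P_k^{(2)}|^2=\tfrac12\langle1+s^2/g_q^2\rangle .$$

Equations (9) and (13) give, up to $O_\prec(\epsilon^3)$,

$$\mathbb E|J_k|^2=\mathbb E\tilde V_{zz}=1-\tfrac T2\langle1+s/g_q\rangle,\qquad \mathbb E|P_k|^2=\mathbb E\tilde V_{aa}=g+T\langle s/g_q\rangle .$$

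Expand $\mathbb E|J_k-v_k|^2$ and $\mathbb E|P_k-gr_k|^2$, using $\mathbb E[\bar v_kJ_k]=\mathbb E[\bar r_kP_k]=1$. Up to $O_\prec(\epsilon^3)$ this yields

$$\mathbb E|v_k|^2=1+\tfrac T2(g+2)\langle g_q^{-1}\rangle,\qquad g\,\mathbb E|r_k|^2=1+\tfrac T2g\langle g_q^{-2}\rangle .$$

The cross-correlation of $r$ and $v$ vanishes by the symmetry $v\to-v$. Finally, $\langle g_q^{-1}\rangle=[g(g+1)]^{-1/2}$ and $\langle g_q^{-2}\rangle=-\partial_g\langle g_q^{-1}\rangle$, which gives (17). ∎

*Decoupling of the normal modes:* The times of interest are of order $\epsilon^{-4}$, so we must identify the drift with an error smaller than $\epsilon^4$. We treat $\phi=\phi^+$. For $\phi^-$ the argument is the same, with $(c,G)$ replaced by $(-c,-G)$. The truncated Burgers drift is

$$B_k(\phi)=-ikGN^{-1/2}\sum_{q,\,k-q\in I}\phi_q\phi_{k-q}.\tag{18}$$

For $X\in\{r,v,J\}$, a *term of type $X$* is an expression

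$$\epsilon k\,\zeta(k)\,N^{-1/2}\sum_{|q|>\Lambda}\alpha(q)\beta(k-q)\,X_q\,x_{k-q},\qquad x\in\{r,v\},\quad|\alpha|,|\beta|,|\zeta|\le C .\tag{19}$$

**Lemma 4.** *For $k\in I$ there are polynomials $W_k=\bar W_{-k}$, with $W_k\prec\epsilon^2$ and $\Gamma(W_k)\prec\epsilon^6$, such that*

$$(\mathcal L+ick)(\phi_k-W_k)=-\tfrac\gamma2k^2\phi_k+B_k(\phi)+D_k+O_\prec(\epsilon^{21/5}).\tag{20}$$

*Here $D_k$ is the sum of a bounded number of terms of type $J$.*

*Proof.* It suffices to take $k>0$ and then conjugate. Call a quantity *removable* if it equals $(\mathcal L+ick)W+O_\prec(\epsilon^{21/5})$ for a polynomial $W$ obeying the two stated bounds.

Put $Q=(\sqrt gJ^{(2)}+P^{(2)})/\sqrt2$. Equations (10) and (14) give

$$(\mathcal L+ick)\phi_k=-\tfrac\gamma2k^2\phi_k-i\epsilon kQ_k+\epsilon^2k\,\mathcal C_k+\eta_k\phi_k^++\eta_k'\phi_k^-+O_\prec(\epsilon^5).\tag{21}$$

Here $\mathcal C_k$ is a finite sum of cubic polynomial forms, and $\eta_k,\eta'_k\prec\epsilon^4$ are constants. Below, these three symbols absorb further terms of the same kind. In particular,

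$$\mathcal L\phi_k^\pm=\mp ick\,\phi_k^\pm+O_\prec(\epsilon^3).\tag{22}$$

(i) *Two low momenta.* When both momenta are low, $Q$ may be replaced by its long-wavelength limit, at a cost $O_\prec(\epsilon^5)$ in (21). That limit is

$$\tfrac1{\sqrt2}\big(\sqrt g\,rv+\tfrac12v^2\big)=\tfrac1{4\sqrt2}\big[3(\phi^+)^2-2\phi^+\phi^--(\phi^-)^2\big].$$

The first term produces $B_k$. By (22), $\mathcal L+ick$ multiplies $\phi_q^+\phi^-_{k-q}$ by $2ic(k-q)$ and $\phi_q^-\phi^-_{k-q}$ by $2ick$, up to $O_\prec(\epsilon^3)$. These frequencies are at least $4\pi c/N$ in modulus. The monomials enter with coefficients $O_\prec(\epsilon^4)$, and there are $O_\prec(1)$ of them. Dividing by the frequencies gives $W\prec\epsilon^2$, with $\Gamma(W)\prec\epsilon^8$ and error $O_\prec(\epsilon^5)$. So both cross terms are removable.

(ii) *A high momentum.* Split each field into its low and high parts and use

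$$xx'-x^{\rm lo}x'^{\rm lo}=x^{\rm hi}x'+x^{\rm lo}x'^{\rm hi}.$$

The rest of $\epsilon kQ_k$ is then a bounded sum of terms of types $r$ and $v$. By (14), a term of type $v$ equals one of type $J$, plus a contribution to $\epsilon^2k\,\mathcal C_k$, plus $O_\prec(\epsilon^5)$.

Given a term $R$ of type $r$, define $W$ by replacing $r_q$ in it with $v_q/(d_qg_q)$. Apply $\mathcal L+ick$ to $W$, and work modulo cubic contributions and $O_\prec(\epsilon^5)$. The second-order part of $\mathcal L$ gives zero, because $k\neq0$. The drift of $v_q$ gives $-R$ and a term of type $J$. The drift of $x_{k-q}$ and the factor $ick$ give terms of type $v$. Their multipliers have the product structure required in (19), because

$$\frac{d_{k-q}}{d_q}=e^{ik}\frac{\bar d_q}{d_q}+\frac{d_k}\Lambda\,\frac\Lambda{d_q},\qquad \frac k{d_q}=\frac k\Lambda\,\frac\Lambda{d_q}.$$

Lemma 2 gives $W\prec\epsilon^3\Lambda^{-1/2}\prec\epsilon^2$. In (11), the weights $|d_q|^2$ and $|d_{k-q}|^2$ cancel the factor $|d_q|^{-2}$, so $\Gamma(W)\prec\epsilon^6$. Thus, up to removable and cubic terms, all high quadratic terms are of type $J$.

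(iii) *Cubic terms.* The part of $\epsilon^2k\,\mathcal C_k$ with all $|q_i|\le\epsilon^{2/5}$ is $O_\prec(\epsilon^{21/5})$ by Lemma 2.

For the rest, let $\mathcal L_0$ be the generator with linearized drift. In the variables $(\sqrt{g_q}\,r_q,v_q)$, this drift is a damped oscillator with frequency $|d_q|\sqrt{g_q}$ and friction $\gamma|d_q|^2$. Since $\gamma\le1$, its propagator has norm at most $Ce^{-\gamma q^2t/C}$. This follows by adding to the oscillator energy a small multiple of $\gamma|d_q|$ times the product of its position and momentum.

The linear drift acts on cubic kernels as the sum of three such generators. Integrating the tensor product of the propagators over time inverts it, with norm at most $C/(\gamma\max q_i^2)$. We obtain a cubic polynomial $W$ whose image under the linear drift is the remaining cubic term. Its kernel is $O_\prec(\epsilon^4/\max q_i^2)$, and hence $O_\prec(\epsilon^{16/5})$.

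The second-order part of $\mathcal L_0$ contracts a pair $v_q,v_{-q}$ with weight $2\gamma|d_q|^2$. This weight cancels the denominator of the kernel, so the result contributes only $O_\prec(\epsilon^4)$ to $\eta_k$ and $\eta'_k$. Moreover, $(\mathcal L-\mathcal L_0)W$ is a sum of forms with prefactor $O_\prec(\epsilon\cdot\epsilon^{16/5})$, and $ckW$ is smaller still. Lemma 2 also gives $W\prec\epsilon^{16/5}$ and $\Gamma(W)\prec\epsilon^{32/5}$. So the cubic terms are removable up to linear terms.

(iv) *Linear terms.* The term $\eta'_k\phi_k^-$ is removed by $W=\eta_k'\phi_k^-/(2ick)$. This proves (20) with an extra term $\eta_k\phi_k$ on the right.

To determine $\eta_k$, multiply by $\bar\phi_k$ and average. By (10) and (13),

$$\mathbb E[\bar\phi_k\mathcal L\phi_k]=-i\sqrt g\sin k-\tfrac\gamma2|d_k|^2 .$$

The choice of $c$ in (4), together with (17), therefore gives

$$\mathbb E[\bar\phi_k(\mathcal L+ick)\phi_k]=-\tfrac\gamma2k^2+O_\prec(\epsilon^5).$$

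The adjoint $\mathcal L^*$ is obtained by reversing the Hamiltonian drift, so $(\mathcal L^*-ick)\phi_k\prec\epsilon^3$. Hence $W_k$ contributes $O_\prec(\epsilon^5)$. Also $\mathbb E[\bar\phi_kD_k]=0$ by (13), and $\mathbb E[\bar\phi_kB_k]\prec\epsilon^5$ by Lemma 3. It follows that $\eta_k\prec\epsilon^{21/5}$. ∎

*Mapping to the stochastic Burgers equation:* The term $D_k$ has size $\epsilon^3$, which is too large to discard directly. We will integrate it by parts against the Dirichlet form.

Let $\chi$ be a smooth radial cutoff on the low modes, equal to one for $|\phi|\le K$ and zero for $|\phi|\ge2K$. With $\partial_k=\partial/\partial\phi_k$, set

$$\mathcal B^\pm=\sum_{k\in I}\Big\{\big[\mp ick\phi_k-\tfrac\gamma2k^2\phi_k\pm\chi B_k\big]\partial_k+\tfrac\gamma2k^2\partial_k\partial_{-k}\Big\},\qquad F_s^\pm=e^{s\mathcal B^\pm}f^\pm .\tag{23}$$

Since $\||\phi|\|_p\le C_pK^{5/8}$, the event $|\phi|>K/2$ has probability smaller than every power of $T$.

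We need derivative bounds on $F_s$ that are uniform in time, and obtain them by Bernstein's method. The rotation $\mp ick\phi_k$ does not affect Euclidean norms of derivatives. Measure time in units of $\epsilon^{-4}$. Then the diffusion coefficients lie in $[K^{-M},K^M]$, and the first three derivatives of the remaining drift are at most $K^M$. Differentiating the backward equation gives, after increasing $M$,

$$(\partial_s-\mathcal B)|\nabla^jF|^2\le-K^{-M}|\nabla^{j+1}F|^2+K^M\sum_{1\le i\le j}|\nabla^iF|^2,\qquad 0\le j\le3 .$$

Thus $\sum_{j=0}^3K^{-(2M+1)j}|\nabla^jF|^2$ is a subsolution. Denote its supremum by $\|F\|_*^2$. The maximum principle gives $\|F_s\|_*\le\|f\|_*$, and the product rule gives $\|ff'\|_*\le C\|f\|_*\|f'\|_*$. We return to the original time unit.

**Lemma 5.** *If $\|f^\pm\|_*\le1$ and $t\le T^{-2-\kappa}$, then with $\delta=K^{-1/5}$,*

$$\big\|e^{t\mathcal L}[f^+(\phi^+)f^-(\phi^-)]-F_t^+(\phi^+)F_t^-(\phi^-)\big\|_{L^2(\mu)}\le C\delta .\tag{24}$$

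This is a strong form of decoupling, since it holds conditionally on the entire microscopic initial state.

*Proof.* Consider first a single mode, and put $U_s=F_s(\phi-W)$. The derivatives of $F_s$ up to order three are $O_\prec(1)$. Also $\Gamma(\phi_k,W_{k'})\prec\epsilon^5$ by Cauchy-Schwarz. Itô's formula and Lemma 4 give

$$(\partial_s-\mathcal L)U_s=-\sum_kD_k\,\partial_kF_s(\phi)+O_\prec(\epsilon^{21/5}).\tag{25}$$

Replacing $\phi-W$ by $\phi$ in the term containing $D_k$ has cost only $O_\prec(\epsilon^3\epsilon^2)$.

We claim that for smooth $Y$, and any function $R$ of the low modes with $|R|\le1$,

$$\Big|\mathbb E\Big[YR\sum_kD_k\partial_kF_s\Big]\Big|^2\le\mathcal E(Y)\big[\delta^2\mathcal E(F_s)+O_\prec(\epsilon^{10})\big].\tag{26}$$

Here $F_s$ is evaluated at $\phi$, so $\mathcal E(F_s)=\frac\gamma2\sum_k|d_k|^2\,\mathbb E|\partial_kF_s|^2$.

Each term of $D_k$ contributes $\sum_{|q|>\Lambda}J_q\Xi_q$ to the sum in (26), where

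$$\Xi_q=\epsilon\,\alpha(q)N^{-1/2}\sum_k\beta(k-q)x_{k-q}\,k\zeta(k)\,\partial_kF_s .$$

Since $k\ne0$ and $|q|>\Lambda$, the derivative $\partial/\partial v_{-q}$ annihilates $R\,\Xi_q$. In (13) it therefore falls only on $Y$. By Cauchy-Schwarz, the square of this contribution to the expectation is at most

$$\mathcal E(Y)\,\gamma^{-1}\,\mathbb E\sum_{|q|>\Lambda}|\Xi_q|^2/|d_q|^2 .$$

Let $\Lambda_i=2^i\Lambda$ for $i\ge0$, and let $x^{(i)}$ be the field with Fourier coefficients $\beta(q)x_q1_{|q|\le3\Lambda_i}$. On the shell $\Lambda_i<|q|\le2\Lambda_i$, the convolution defining $\Xi$ is multiplication by $x^{(i)}$ in position space. Parseval's identity gives

$$\sum_{|q|>\Lambda}\frac{|\Xi_q|^2}{|d_q|^2}\le C\epsilon^2\Theta^2\sum_kk^2|\partial_kF_s|^2,\qquad \Theta=\sum_i\Lambda_i^{-1}\|x^{(i)}\|_\infty .$$

Each point value of $x^{(i)}$ is a centered linear functional with Lipschitz constant $C\Lambda_i^{1/2}$. The supremum of this trigonometric polynomial is bounded by a constant times its maximum over $O(N\Lambda_i)$ equally spaced points. Hence (12) gives

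$$\|\Theta\|_p\le C_p(N\Lambda)^{1/p}\Lambda^{-1/2},\qquad p\ge4 .\tag{27}$$

So $\Theta^2\le K^{1/20}/\Lambda$ outside an event whose probability is smaller than every power of $T$. On that event we use $|\nabla F_s|\le K^M$ and (27). Off it, the coefficient of $\mathcal E(F_s)$ is at most

$$C\gamma^{-2}\epsilon^2K^{1/20}/\Lambda\le CK^{-9/20}\le\delta^2 .$$

This proves (26).

Now put $Y_s=e^{s\mathcal L}U_0-U_s$, so that $Y_0=0$. Equations (25) and (26) give

$$\frac d{ds}\|Y_s\|_2^2+\mathcal E(Y_s)\le\delta^2\mathcal E(F_s)+O_\prec(\epsilon^{21/5}).\tag{28}$$

The bounds on $W$ imply

$$\mathcal E(F_s)\le2\mathcal E(U_s)+O_\prec(\epsilon^6)\le4\mathcal E(Y_s)+4\mathcal E(e^{s\mathcal L}U_0)+O_\prec(\epsilon^6).$$

Moreover $\int_0^\infty\mathcal E(e^{s\mathcal L}U_0)\,ds\le\frac12\|U_0\|_2^2\le\frac12$. Absorb $4\delta^2\mathcal E(Y_s)$ into the left side of (28) and integrate. This gives

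$$\|Y_t\|_2^2+\tfrac12\int_0^t\mathcal E(Y_s)\,ds\le2\delta^2+CK^M\epsilon^{1/5}.$$

We choose $\kappa_0$ so small that the last term is at most $\delta^2$ for small $T$. This is possible because $M$ is absolute. It proves (24) for a single mode, and also

$$\int_0^t\mathcal E(F_s^\pm)\,ds\le C.\tag{29}$$

For the product $U^+U^-$ there is one new term, because both modes feel the same noise:

$$-2\Gamma(U^+,U^-)=\gamma\sum_kk^2\,\partial_kF^+\partial_{-k}F^-+O_\prec(\epsilon^5).$$

This term oscillates. Differentiating (23) and using (22), we find that $\partial_s-\mathcal L$ multiplies $\partial_kF^+\partial_{-k}F^-$ by $-2ick$, up to $O_\prec(\epsilon^3)$. It is therefore cancelled, up to $O_\prec(\epsilon^5)$, by taking

$$U=U^+U^-+\sum_k\frac{\gamma k}{2ic}\,\partial_kF^+\partial_{-k}F^- .$$

The added sum is $O_\prec(\epsilon^2)$. Apply (26) with $R=F^\mp_s$ and repeat the energy estimate. The derivative of $\|Y_s\|_2^2$ is now at most $2\delta^2[\mathcal E(F_s^+)+\mathcal E(F_s^-)]+O_\prec(\epsilon^{21/5})$. Integration and (29) prove (24). ∎

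*Proof of Theorem 1.* Let $\mathcal B'$ generate the Galerkin truncation of one equation (5) to $0<|q|\le\Lambda'$, where $\Lambda'>2\Lambda$. Its stationary law is standard Gaussian. As $\Lambda'\to\infty$, this stationary process converges in law to the Cole-Hopf solution [15].

For $k\in I$, its nonlinear drift differs from $\pm B_k$ by

$$\mp ikGN^{-1/2}\sum_{\Lambda<|q|\le\Lambda'}u_q\,\big(1_{|k-q|\le\Lambda'}+1_{|k-q|\le\Lambda}\big)\,u_{k-q}.$$

This has the structure (19), with $u_q$ in place of $J_q$ and Gaussian integration by parts in place of (13). The bound (27) is uniform in $\Lambda'$. The single-mode proof of Lemma 5, with $W=0$, thus gives $\|e^{t\mathcal B'}f-F_t\|_2\le C\delta$ uniformly in $\Lambda'$.

Now use the Markov property in both expectations in (6), with $u^\pm$ truncated at $\Lambda'$, starting from the last time. At each step apply Lemma 5 or its Galerkin counterpart, together with the product bound for $\|\cdot\|_*$. Up to $C\delta$, both expectations reduce to the average of the same product $F^+F^-$, with $\|F^\pm\|_*\le C$. One average is under $\mu$ and the other is Gaussian. By Lemma 3 they differ by $O_\prec(\epsilon)$. Let $\Lambda'\to\infty$ and note that $\delta=T^{4\kappa/5}$. ∎

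*Dynamical structure factor:* We use the following known facts about the KPZ equation $\partial_th=\frac12\partial_x^2h+\frac12(\partial_xh)^2+\xi$ on the line, started from two-sided Brownian motion. Its solution is $h=\log Z$, where $Z$ is the partition function of the continuum directed polymer. Let $\pi_t$ be the quenched law of the endpoint of the polymer started at the origin.

(a) As measures, $\mathbb E\pi_t=\frac12\partial_x^2\operatorname{Var}h(t,x)$ [16].

(b) For fixed $w$, the variable $(t/2)^{-1/3}[h(t,2^{1/3}t^{2/3}w)+t/24]$ converges in law, up to a deterministic shift, to the Baik-Rains distribution with parameter $w$ ([17], Theorem 2.17). Its variance $\mathsf g(w)$ defines the probability density $f_{\rm KPZ}=\mathsf g''/4$ [3].

(c) At $w=0$, the variables in (b) have uniformly bounded exponential moments for large $t$ ([18], Theorems 1.13 and 1.14).

Since $h(t,x)-h(t,0)$ is Gaussian with variance $|x|$, (c) gives uniform integrability at every $w$. The variances in (b) therefore converge. By (a) they are convex in $w$, so their second derivatives converge as measures. Thus $\mathbb E\pi_t$, rescaled by $2^{1/3}t^{2/3}$, converges weakly to $f_{\rm KPZ}$.

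*Proof of Theorem 2.* The hypotheses imply $k\in I$ and $t\le N\ell/\gamma\le T^{-2-\kappa}$ for small $T$. The modes have uniformly bounded fourth moments by (12). Apply Theorem 1 to smooth truncations of their real and imaginary parts, and then remove the truncation. This reduces (7) to the same assertion for $u^\pm$. The cross-correlations of $u^\pm$ vanish by independence.

Pass to the frame moving with velocity $\pm c$, and measure length in units of $\ell$ and time in units of $\ell^2/\gamma$. Up to the sign of $u$, (5) becomes the derivative of the standard KPZ equation on a circle, with

$$L=N/\ell,\qquad k'=k\ell,\qquad t'=\tau/(\sqrt2\,k'^{3/2}).$$

Thus $t'\to\infty$, $L/t'\to\infty$ and $k'\,2^{1/3}t'^{2/3}=\tau^{2/3}$. We drop the primes.

Add an independent Gaussian spatial mean of variance $1/L$, so that the initial field is periodic white noise. By Galilean invariance this multiplies the correlation by $e^{-k^2t^2/2L}$, which tends to one.

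Lift the polymer to the line, with periodic noise, and call its endpoint law $\pi_t^L$. The derivative of $h(t,x)$ with respect to $u_k(0)$ is the average of $e^{iky}/(ik\sqrt L)$ over the endpoint $y$ of the polymer started at $x$, up to a constant in $x$. Gaussian integration by parts and translation invariance give

$$\mathbb E[\bar u_k(0)u_k(t)]=\mathbb E\int e^{iky}\,\pi_t^L(dy).\tag{30}$$

Couple the periodic and infinite systems by using the same noise and initial data on $(-L/2,L/2)$. Paths that stay in this interval have the same weight in both systems. In both, the initial height has variance at most $|y|+y^2/L$ at $y$. For a standard Brownian motion $\mathsf B$ and $L\ge8t$, the expected weight of the remaining paths is therefore at most

$$\mathbb E\Big[1_{\max_{s\le t}|\mathsf B_s|\ge L/2}\;e^{|\mathsf B_t|/2+\mathsf B_t^2/2L}\Big]\le Ce^{Ct-L^2/16t}.$$

By (b), the partition function on the line exceeds $e^{-t}$ with probability tending to one. Since $L/t\to\infty$, the total variation distance between $\pi_t^L$ and $\pi_t$ tends to zero in probability. Hence (30) converges to $\hat f_{\rm KPZ}(\tau^{2/3})$, which proves (7). Equation (8) follows from $\rho_k=\epsilon(\phi_k^++\phi_k^-)/\sqrt{2g}$. ∎

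In conclusion, the KPZ structure factor proposed for the discrete GPE is an exact low-temperature limit in the presence of a number-conserving bath, even one whose strength tends to zero as $T^\kappa$. The bath sets the crossover length $\ell$ but drops out of both the sound velocity and the line width. We have used the nearest-neighbor Laplacian rather than the spectral one simulated in Ref. [5], and we have not optimized $\kappa_0$. Larger rings and longer times, up to the scale of phase slips, are not covered. The case $\gamma=0$ would require a proof that the Hamiltonian chaos supplies its own dissipation.
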